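\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\XX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\ff}{\mathsf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\Mbar}{\overline{\mathcal M}}
\DeclareMathOperator*{\Res}{Res}
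\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}

\title{The BKMP conjecture without semi-projectivity:\\ topological recursion for all formal toric\\ Calabi--Yau 3-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
The BKMP conjecture states that the topological recursion on the mirror curve computes the open and closed Gromov--Witten invariants of a toric Calabi--Yau 3-fold. It is known for semi-projective toric Calabi--Yau 3-orbifolds and for local curves.

We remove the semi-projectivity hypothesis. We prove the conjecture in all genera, with any collection of inner and outer branes, for every toric Calabi--Yau 3-orbifold. The theorem also covers formal ones, glued from finitely many lattice triangles with no convexity, projectivity or planarity condition, and it allows an independent K\"ahler parameter on each edge. The mirror curve is obtained by sewing the mirror curves of the vertices. We show that the localization sums and the invariants of this curve solve the same system of equations, which has only one solution. As an application, the recursion on a genus two curve in its Jacobian computes the invariants of the banana configuration.
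\end{abstract}

\section{Introduction}

The Gromov--Witten invariants of a toric Calabi--Yau 3-fold are given by localization, as sums over graphs whose number grows with the degree. Mari\~no \cite{Mar} and Bouchard, Klemm, Mari\~no and Pasquetti \cite{BKMP} conjectured that in each genus all degrees are summed by finitely many residues: the generating functions are the invariants $\omega_{g,n}$ which the topological recursion \cite{EO07} attaches to the mirror curve.

\medskip\noindent{\bf Earlier work.}
The conjecture was proved for $\CC^3$ by Chen \cite{Chen} and Zhou \cite{Zhou}, and for smooth toric K\"ahler quotients by Eynard and Orantin \cite{EO15}. Fang, Liu and Zong extended it to affine orbifolds \cite{FLZa} and then to semi-projective orbifolds \cite{FLZb}. Fang, Liu, Yu and Zong added descendants \cite{FLYZa}, and several inner or outer branes with fractional framings \cite{FLYZb}.

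All these theorems assume {\bf semi-projectivity}: the fan is the cone over a regular triangulation of a convex polygon. The only other geometries for which we know of a proof are the local curves $\mathcal O(p-1)\oplus\mathcal O(-p-1)\to\mathbb P^1$. Their mirror curve was proposed in \cite{Mar}. The closed sector was treated by Eynard \cite{Ey08}, and both sectors by Guo, Xu and Zhang \cite{GXZ}.

The A-model does not need this hypothesis. Localization makes sense for non-convex polygons, for non-regular triangulations, and for the formal toric Calabi--Yau 3-folds of Li, Liu, Liu and Zhou \cite{LLLZ}. The latter include doubly periodic geometries \cite{HIV,KL}, such as the banana configuration \cite{Bryan}. The difficulty is on the B-model side. The usual (Hori--Vafa) mirror curve has a convex Newton polygon, and its large radius limits correspond to regular triangulations only.

\medskip\noindent{\bf Results.}
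Let $\XX$ be any finite collection of lattice triangles, glued by translations along some of their sides. We construct a family of spectral curves depending on one parameter $Q_e$ for each glued side, and on parameters $\tau$ for the twisted sectors. Theorem \ref{thmain} states that
\[
\omega_{g,n}=(-1)^{g-1+n}\,\dd_1\cdots\dd_n\,\cF_{g,n}\quad(n\ge1),\qquad
F_g=(-1)^{g-1}\cF_g\quad(g\ge2),
\]
with the usual subtractions for the disc and the annulus. Here $\cF_{g,n}$ and $\cF_g$ are the open and closed potentials of $\XX$, and each boundary may lie on any inner or outer brane. The theorem also determines $\cF_0$ and $\cF_1$, and gives convergence in $(Q,\tau)$ on a polydisc which does not depend on $g$ and $n$.

The curve has a simple description (proposition \ref{propcurve}). For smooth $\XX$ it is an arbitrary curve near a maximally degenerate point of the moduli space of pointed curves, and $\dd x,\dd y$ are the differentials with prescribed periods on the vanishing cycles and around the punctures. For semi-projective $\XX$ and geometric values of the $Q_e$ it is the Hori--Vafa curve. For the banana configuration it is a theta divisor (corollary \ref{corbanana}). Even for semi-projective $\XX$ the theorem says more than the known one, since the $Q_e$ need not satisfy the relations of $H_2(\XX)$.

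\medskip\noindent{\bf Sketch of the proof.}

-- We cut small discs out of the mirror curves of the vertices, around their punctures and branchpoints. The remaining surface $U$ does not depend on the parameters. The mirror curve is described by a 1-form $\phi$ on $U$, which solves a quadratic equation (proposition \ref{propsew}).

-- The restrictions to $U$ of the $\omega_{g,n}$ satisfy a system of equations, of which the equation for $\phi$ is the first. A sum over graphs satisfies the same system, so the two agree (theorem \ref{thsew}).

-- The weights of these graphs are the weights of localization (lemma \ref{lemedge} and theorem \ref{thvertex}).

No genus zero mirror theorem for $\XX$ is used.

\smallskip
Several ideas come from earlier work. The picture of the B-model as a theory glued from pairs of pants is due to \cite{ADKMV}. The comparison of localization graphs with such a decomposition, including the unstable vertices, is the strategy of \cite{EO15}. Describing deformations of a spectral curve by a quadratic equation is an idea of Kontsevich and Soibelman \cite{KS}. Sewing of Bergman kernels is classical \cite{Fay,Yam}, and a factorization of the recursion at a different kind of node, the conifold, is proved in \cite{CCFZ}. Curves near a maximal degeneration appear as mirrors of trivalent configurations in \cite{AEK}. The computation at one vertex is that of \cite{Ey11,FLZa}; we redo it because we need the exact signs on all three legs.

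\medskip
The sections are arranged as follows:
\begin{itemize}
\item Section 2 describes the geometries and constructs their mirror curves.
\item Section 3 recalls the localization formula and defines the potentials.
\item Section 4 states and proves the theorem, and section 5 concludes.
\item Appendix A states the results on the recursion that we use. Appendices B and C contain the analysis of sewing and the computation of the vertex.
\end{itemize}

\section{Geometry of formal toric Calabi--Yau 3-orbifolds}

\subsection{Triangles and gluing}

Let $N=\ZZ^2$. If $\epsilon$ is a side of a triangle with vertices in $N$, we denote its lattice length by $m_\epsilon$ and its primitive inward normal by $d_\epsilon\in\Hom(N,\ZZ)$.

\begin{definition}
A \emph{formal toric Calabi--Yau 3-orbifold} $\XX$ is a finite collection of triangles with vertices in $N$, together with a pairing $\epsilon\leftrightarrow\epsilon'$ of some of their sides, such that $m_{\epsilon'}=m_\epsilon$ and $d_{\epsilon'}=-d_\epsilon$. A pair $e=\{\epsilon,\epsilon'\}$ is a \emph{compact edge}, and an unpaired side is a \emph{non-compact edge}.
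\end{definition}

The cone over a triangle $\sigma$ defines a chart $[\CC^3/G_\sigma]$. A compact edge $e$ defines, after translating one of its triangles, a toric orbifold with two charts and one compact invariant curve $l_e$. The Calabi--Yau torus $N\otimes\CC^*$ acts on all of these. If all triangles have area $1/2$ we call $\XX$ \emph{smooth}; this is the setting of \cite{LLLZ}. Every toric Calabi--Yau 3-orbifold gives an example, in which the triangles lie in one plane and are glued along their common sides.

We attach a variable $Q_e$ to each compact edge. We attach a variable $\tau_b$ to each lattice point $b$ of the glued surface which is not a vertex.

\subsection{Local data and framing}

Let $\sigma$ have counterclockwise vertices $b_1,b_2,b_3$. We write every $\lambda\in N\otimes\CC$ as $\sum\lambda_ib_i$ with $\sum\lambda_i=0$. The group $G=G_\sigma$ is $N/\langle b_i-b_j\rangle$. For $\lambda\in N$ with class $h=[\lambda]\in G$, put
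\[
n_i=\lfloor\lambda_i\rfloor,\qquad c_i=\lambda_i-n_i,\qquad |h|=\sum c_i=-\sum n_i,\qquad b_h=\sum c_ib_i\in N .
\]
The $c_i$ depend only on $h$, which acts on $\CC^3$ with eigenvalues $e^{2\pi\ii c_i}$. Its age $|h|$ is $0$, $1$ or $2$. The map $h\mapsto b_h$ identifies the elements of age one with the lattice points of $\sigma$ other than its vertices.

\begin{definition}
A \emph{framing} is a vector $\ff\in N\otimes\CC$ with $d_\epsilon(\ff)\ne0$ for every side $\epsilon$. We also fix $\ff'$ with $\det(\ff,\ff')=1$.
\end{definition}

The coordinates $w_1,w_2,w_3$ of $\ff$ in $\sigma$ are the tangent weights of the chart. They are non-zero and their sum is zero.

Whenever a side $\epsilon$ is under discussion, we number the vertices so that $\epsilon=[b_2,b_3]$. Then $m_\epsilon d_\epsilon(\lambda)=|G|\lambda_1$. We put
\[
H_\epsilon=N/\ZZ(b_2-b_3),\qquad H_\epsilon^+=\{\lambda\in H_\epsilon: d_\epsilon(\lambda)>0\},\qquad
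k=\frac{d_\epsilon(\lambda)}{d_\epsilon(\ff)}=\frac{\lambda_1}{w_1}.
\]

\subsection{The mirror of a vertex}

Let $\TT=\Hom(N,\CC^*)$, with monomials $Z^\lambda$, and put $z_i=Z^{b_i}$. Let $C_\sigma$ be the smooth completion of $\{z_1+z_2+z_3=0\}\subset\TT$, with the multivalued functions
\[
x=-\log Z^{\ff}=-\sum w_i\log z_i,\qquad y_0=-\log Z^{\ff'} .
\]
The function $t=-z_1/z_3$ makes $C_\sigma$ a Galois cover of $\mathbb P^1$ with group $\Hom(G,\CC^*)$, ramified only over $0,1,\infty$. The form
\[
\varpi=\frac{z_1\dd z_2-z_2\dd z_1}{z_1z_2z_3}=-\frac{\dd t}{z_3\,t(1-t)}
\]
is invariant under cyclic renumbering, and $\dd x=(w_3z_2-w_2z_3)\varpi$. So $\dd x$ has $|G|$ simple zeros $a$, the \emph{branchpoints}, at which $(z_1,z_2,z_3)$ is proportional to $(w_1,w_2,w_3)$. Choose $\zeta$ near $a$ with $x=x(a)+\zeta^2/2$, and put $y'_a=(\dd y_0/\dd\zeta)(a)$. At $a$ we have $\dd^2x/\dd t^2=-w_3^3/(w_1w_2)$ and
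\begin{equation}\label{eqyprime}
\dd y_0=\frac{z_3\varpi}{|G|w_3},\qquad\text{so that}\qquad (y'_a)^2=-\frac1{|G|^2w_1w_2w_3}.
\end{equation}

The side $\epsilon$ corresponds to the $m_\epsilon$ \emph{punctures} over $t=0$, at each of which $Z^\lambda$ has order $d_\epsilon(\lambda)$. Near them, define a $\TT$-valued map $X=X_\epsilon$ by
\begin{equation}\label{eqX}
X^\lambda=Z^\lambda(1-t)^{kw_2-\lambda_2}.\qquad\text{Then}\qquad
X^{b_2-b_3}=-1,\qquad \dd\log X^\lambda=-k\,\dd x .
\end{equation}
This is the projection, at constant $x$, onto the $m_\epsilon$ cylinders $\{X^{b_2-b_3}=-1\}$. The punctures are distinguished by the value of $X^v$, where $v=(b_2-b_3)/m_\epsilon$.

Let $\cA_\sigma\subset H_1(C_\sigma,\CC)$ be the annihilator of the antiholomorphic differentials. It is Lagrangian and Galois invariant, and no non-zero holomorphic differential vanishes on it. Let $B_\sigma$ be the Bergman kernel with vanishing periods on $\cA_\sigma$. Finally put
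\[
\eta_h=-\frac{Z^{b_h}\varpi}{|G|}\quad(|h|=1),\qquad
\eta_\tau|_{C_\sigma}=\sum_{|h|=1}\tau_{b_h}\eta_h .
\]
These forms have at most simple poles, at punctures only.

\subsection{Sewing}\label{secsew}

The next construction applies to any \emph{sewing datum}, which consists of:
\begin{itemize}
\item a compact, possibly disconnected Riemann surface $C^0$, with differentials $\dd x,\dd y_0$ having at most simple poles. The poles $\nu$ of $\dd x$ are the punctures. Every component contains one, and $\dd y_0$ has no other poles. The zeros $a$ of $\dd x$ are simple, and $\dd y_0(a)\neq0$;
\item a Lagrangian subspace $\cA^0\subset H_1(C^0,\CC)$ on which no non-zero holomorphic differential vanishes, and the Bergman kernel $B^0$ normalized on it;
\item at each puncture, a coordinate $s_\nu$ in which $\dd x$ is a constant multiple of $\dd s_\nu/s_\nu$. We write $\dd y_0=\text{const}\cdot\dd x+\dd\hat y_\nu$, with $\hat y_\nu$ holomorphic and zero at $\nu$;
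\item a pairing $\nu\leftrightarrow\nu'$ of some punctures, such that $(\dd x,\dd y_0)$ has opposite residues at paired punctures;
\item a differential $\eta_\tau$, linear in parameters $\tau$, with at most simple poles, at punctures only.
\end{itemize}

Fix a small $\rho>0$. Let $U$ be the complement in $C^0$ of the discs $|s_\nu|<\rho$ and $|\zeta|<\rho$ around the punctures and branchpoints. We write $\gamma_c$ for the boundary circle around $c$, oriented counterclockwise around $c$. On $\gamma_a$ a bar denotes the involution $\zeta\mapsto-\zeta$. Let $\cE$ be the Banach space of 1-forms continuous on $U$ and holomorphic inside, whose Fourier series on the $\gamma_c$ converge absolutely. Its norm is the $\ell^1$ norm of the Fourier coefficients.

\begin{definition}\label{defsewn}
Let $q_\nu=q_{\nu'}$ be small non-zero numbers. A \emph{sewn curve} with parameters $(q,\tau)$ is a compact Riemann surface $C\supset U$, together with $\phi\in\cE$, such that:
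\begin{enumerate}
\item[(S1)] $C$ is obtained from $U$ by putting back the discs of the unpaired punctures, by joining $\gamma_\nu$ to $\gamma_{\nu'}$ with the \emph{neck} $s_\nu s_{\nu'}=q_\nu$, and by filling each $\gamma_a$ with a disc on which $x$ extends as a double cover with one branchpoint;
\item[(S2)] $\dd y:=\dd y_0+\dd(\phi/\dd x)$ extends to $C$. It is holomorphic except for at most simple poles at the unpaired punctures, and it is non-zero at the branchpoints;
\item[(S3)] $\phi-\eta_\tau$ has zero periods on all the $\gamma_c$ and on $\cA^0$.
\end{enumerate}
\end{definition}

The form $\dd x$ extends to $C$ by (S1), and $y\,\dd x=y_0\,\dd x+\phi$ on $U$. We do not ask $e^{-x}$ and $e^{-y}$ to be single-valued. Let $\cA\subset H_1(C,\CC)$ be spanned by $\cA^0$ and the $\gamma_\nu$.

\begin{proposition}\label{propsew}
There is a polydisc $\DD$ centred at $(q,\tau)=0$ such that each point of $\DD$ with all $q_\nu\ne0$ is the parameter of exactly one sewn curve with $\phi$ small. These curves extend to a holomorphic family of nodal curves over $\DD$. The form $\phi$ is holomorphic on $\DD$ and vanishes at the origin. The Bergman kernel $B$ normalized on $\cA$ exists and, away from the nodes, is holomorphic on $\DD$.
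\end{proposition}

The proof is in appendix \ref{appsew}.

\subsection{The mirror curve and the mirror map}

\begin{definition}\label{defmirror}
Take $C^0=\bigsqcup C_\sigma$ and $\cA^0=\bigoplus\cA_\sigma$, with $\eta_\tau$ as above. For each side choose $\lambda^0$ with $d_\epsilon(\lambda^0)=1$, making opposite choices on paired sides, and put $s_\nu=X_\epsilon^{\lambda^0}$. For a compact edge $e=\{\epsilon,\epsilon'\}$, pair the punctures of $\epsilon$ and $\epsilon'$ at which $X^v$ has the same value, and put $q_\nu=Q_e$. The resulting sewn curve $(C,\dd x,\dd y,B)$ is the \emph{mirror curve} of $\XX$ at $(Q,\tau)$.
\end{definition}

On the necks of $e$ we thus have $X_\epsilon^\lambda=Q_e^{d_\epsilon(\lambda)}X_{\epsilon'}^\lambda$, which we abbreviate to $X_\epsilon=Q_e^{d_\epsilon}X_{\epsilon'}$. On $U\cap C_\sigma$, let $Z_\sigma$ be the $\TT$-valued map obtained from $Z$ by keeping $x$ and replacing $y_0$ with $y=y_0+\phi/\dd x$. It extends to the adjacent discs and necks.

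\begin{proposition}\label{propcurve}
\begin{enumerate}
\item On the necks of $e$ we have $Z_\sigma=Q_e^{d_\epsilon}Z_{\sigma'}$.
\item If $\XX$ is smooth, the family over $\DD$ is, near the origin, the universal deformation of a maximally degenerate stable pointed curve. The form $\dd\log Z_\sigma^\lambda$ extends to $C$ as the unique differential with at most simple poles at the punctures and period $2\pi\ii\,d_\epsilon(\lambda)$ on the circle of each side $\epsilon$.
\item Let $\XX$ be a toric orbifold and $Q_e=e^{-\mathbf t_e}$, where $\mathbf t_e$ is the degree of a class $\mathbf t\in\mathrm{Pic}(\XX)\otimes\CC$ on the coarse curve of $l_e$. Then translates of the $Z_\sigma$ glue to a meromorphic map from $C$ to $\TT$. The Newton polygon of the image cycle is obtained by putting the unpaired sides in convex order. If $\XX$ is semi-projective and all $\mathrm{Re}\,\mathbf t_e$ are large, the map is an isomorphism onto a Hori--Vafa curve of $\XX$.
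\end{enumerate}
\end{proposition}

\begin{proof}
1. The map $Z_\sigma$ is $X_\epsilon$ shifted by $\hat y_\nu+\phi/\dd x$ in the $y$ direction. By (S2) the shifts on the two sides of a neck differ by a constant. By (S3) this constant is the difference of the values of $\eta_\tau/\dd x$ at $\nu$ and $\nu'$. The value of $\eta_h/\dd x$ at $\nu$ is $X^{b_h-b_2}/(m_\epsilon d_\epsilon(\ff))$ if $b_h\in\epsilon$, and zero otherwise. Passing to $\epsilon'$ exchanges $b_2$ and $b_3$ and changes the sign of $d_\epsilon$. Since $X^{b_2-b_3}=-1$, the two values agree.

2. The components of the central fibre are spheres with three special points, so its deformation space is the product of the smoothing spaces of its nodes. Our family has the equation $ss'=Q_e$ at the node $e$, hence it is universal. The periods are unchanged by $\phi$, and they determine the form because the vanishing cycles span $\cA$.

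3. The class $\mathbf t$ is represented by a piecewise affine function whose linear parts satisfy $u_\sigma-u_{\sigma'}=\mathbf t_ed_\epsilon$. By 1, the maps $e^{u_\sigma}Z_\sigma$ glue. The monomial $Z^\lambda$ has order $d_\epsilon(\lambda)$ at each of the $m_\epsilon$ punctures of an unpaired side, and this gives the Newton polygon.

In the semi-projective case this polygon is the union $P$ of the triangles. Consider the punctures along one edge of $P$, with primitive direction $v$. The values of $Z^v$ at these punctures are distinct. Indeed, for one side $\epsilon$ they are close to the $m_\epsilon$-th roots of $-1$, up to a common factor, and the factors of different sides are far apart by strict convexity of $\mathrm{Re}\,\mathbf t$. So a point of the toric boundary has a single, simple preimage, and the map is birational onto its image. The punctured curve has Euler characteristic $-\sum|G_\sigma|=-2\,\mathrm{area}(P)$. By Pick's formula the genus of $C$ is the number of interior lattice points of $P$. This is the arithmetic genus of the image, which is therefore smooth.
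\end{proof}

In case 3, condition (S3) expresses $\mathbf t$ and $\tau$ through periods of $y\,\dd x$, as the mirror map of \cite{EO15,FLZb} does. For a non-convex polygon the Newton polygon need not be the convex hull. For $\mathcal O(1)\oplus\mathcal O(-3)$, the hull is a triangle of area $3/2$, whereas the Newton polygon is a quadrilateral of area $2$.

\section{A-model side}

\subsection{Vertices}

The equivariant Chen--Ruan cohomology $V$ of $[\CC^3/G]$ has a basis $\one_h$, $h\in G$, with
\[
\one_h\one_{h'}=\one_{h+h'}\prod_iw_i^{c_i(h)+c_i(h')-c_i(h+h')},\qquad
(\one_0,\one_h)=\frac{\delta_{h,0}}{|G|w_1w_2w_3}.
\]
Let $\one^h$ be the dual basis, and put $\tau_\sigma=\sum_{|h|=1}\tau_{b_h}\one_h$. We write $\langle\cdots\rangle_{g,n}$ for the equivariant descendant invariants of $[\CC^3/G]$, with $\psi$ classes pulled back from $\Mbar_{g,n}$. Define the Stirling series
\[
\hat\Gamma_c(s)=\exp\sum_{j\ge1}\frac{(-1)^{j+1}B_{j+1}(c)}{j(j+1)\,s^j}\ \sim\ \frac{\Gamma(s+c)}{\sqrt{2\pi}\,s^{s+c-1/2}e^{-s}},
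\]
where the $B_j(c)$ are the Bernoulli polynomials. We use Givental's unit-preserving action on cohomological field theories in the convention of \cite{PPZ}, where a leg carries $R^{-1}(\psi)$.

\begin{theorem}[Jarvis--Kimura \cite{JK}, Tseng \cite{Tseng}; see \cite{FLZa}]\label{thQRR}
For $2g-2+n>0$, the invariants $\langle\cdots\rangle_{g,n}$ are those of the cohomological field theory obtained from the Frobenius algebra $V$ by the action of $R$, where
\[
R^{-1}(1/u)\,\one_h=\prod_{i=1}^3\hat\Gamma_{c_i(h)}(uw_i)\ \one_h .
\]
\end{theorem}

The unstable conventions are
\[
\Big\langle\frac\alpha{w-\psi}\Big\rangle_{0,1}=w\,(\alpha,\one_0),\quad
\Big\langle\frac\alpha{w-\psi},\beta\Big\rangle_{0,2}=(\alpha,\beta),\quad
\Big\langle\frac\alpha{w-\psi},\frac\beta{w'-\psi}\Big\rangle_{0,2}=\frac{(\alpha,\beta)}{w+w'},
\]
and all other unstable brackets are zero.

\subsection{Localization}

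Let $e=\{\epsilon,\epsilon'\}$ be a compact edge. The torus-fixed covers $f$ of $l_e$ by a sphere with two orbifold points are indexed by $\lambda\in H_\epsilon^+$. Such a cover has degree $d=d_\epsilon(\lambda)$ on coarse spaces and $m_\epsilon d$ automorphisms. Its monodromies at the two ends are $[\lambda]$ and $[-\lambda]$, and the tangent weight of its coarse domain at the first end is $1/k$. Let $\mathbf h(\lambda)$ be the equivariant Euler class of $H^1(f^*T\XX)$, divided by that of the moving part of $H^0(f^*T\XX)$.

We consider connected graphs in which a vertex is labelled by a triangle $\sigma$ and a genus $g_v$. A half-edge is labelled by a side $\epsilon$ of that triangle and by $\lambda\in H^+_\epsilon$, and an edge joins $(\epsilon,\lambda)$ to $(\epsilon',-\lambda)$. A vertex may also carry any number of unnumbered \emph{leaves}. The genus of a graph is $\sum g_v+b_1$.

The localization formula \cite{GP,Liu} expresses the genus $g$ potential as the sum over these graphs, weighted by $1/|\Aut|$ and by the following factors. An edge contributes $Q_e^d\,\mathbf h(\lambda)/(m_\epsilon d)$. A vertex contributes the bracket of genus $g_v$ with an insertion $\one^{[\lambda]}/(1/k-\psi)$ for each half-edge and an insertion $\tau_\sigma$ for each leaf. For a formal $\XX$ this formula is the definition of the invariants, as in \cite{LLLZ}.

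For $\lambda\in N$ with $d_\epsilon(\lambda)>0$ and class $h$, put $\mu_i=c_i-kw_i$. Then $\mu_1=-n_1$ and $\sum\mu_i=|h|$. The \emph{disc factor} is
\begin{equation}\label{eqdisc}
D(\lambda)=(-1)^{n_2}\,k^{1-|h|}\,\frac{\Gamma(\mu_2)}{n_1!\,\Gamma(1-\mu_3)}
=(-1)^{n_2}\,\frac{k^{1-|h|}}{n_1!}\prod_{j=1}^{n_1+|h|-1}(\mu_2-j).
\end{equation}
Up to orientation and normalization conventions it is the one of \cite{Ross,FLT}. Both $D(\lambda)$ and $X^\lambda$ change sign under $\lambda\mapsto\lambda+b_2-b_3$, so all the products below are defined on $H_\epsilon$. Factorizations of the following kind go back to \cite{DF,Ross}. With our sign, no phase appears.

\begin{lemma}\label{lemedge}
$\mathbf h(\lambda)=D(\lambda)\,D'(-\lambda)$, where $D'$ is the disc factor of $\epsilon'$.
\end{lemma}

\begin{proof}
Both sides are rational in $\ff$, which we may take generic. Primes refer to $-\lambda$ in the triangle $\sigma'$, whose counterclockwise vertices are $b_4,b_3,b_2$. The relation $\lambda_1b_1+\lambda_4'b_4+\sum_{i=2,3}(\lambda_i+\lambda_i')b_i=0$ gives $k'=-k$ and $w_i'=w_i-(\lambda_i+\lambda'_i)/k$. Hence $\mu_i'=-\mu_i-n_i-n_i'$ for $i=2,3$.

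The bundle $f^*T\XX$ is a sum of three line bundles. The tangent one has sections of weights $(n_1-j)/k$ for $0\le j\le n_1+n_4'$. The normal one of index $i$ has degree $\lambda_i+\lambda_i'$ and ages $c_i,c_i'$. Its weights are $-(\mu_i+j)/k$, in $H^0$ for $0\le j\le n_i+n_i'$ and in $H^1$ for $n_i+n_i'<j<0$. Therefore
\[
\mathbf h(\lambda)=\frac{(-1)^{n_4'}k^{n_1+n_4'}}{n_1!\,n_4'!}\prod_{i=2,3}(-k)^{n_i+n_i'+1}\frac{\Gamma(\mu_i)}{\Gamma(1-\mu_i')} .
\]
The reflection formula gives $\Gamma(\mu_3)/\Gamma(1-\mu_3')=(-1)^{n_3+n_3'+1}\Gamma(\mu_3')/\Gamma(1-\mu_3)$. Thus
\[
\mathbf h(\lambda)=(-1)^{n_2}k^{1-|h|}\frac{\Gamma(\mu_2)}{n_1!\,\Gamma(1-\mu_3)}\cdot(-1)^{n_3'}(-k)^{1-|h'|}\frac{\Gamma(\mu_3')}{n_4'!\,\Gamma(1-\mu_2')}. \qedhere
\]
\end{proof}

\subsection{Open and closed potentials}

As in \cite{EO15,FLZb,FLYZb}, open invariants are defined by adding one disc for each boundary. Put
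\[
I_\lambda=\frac{D(\lambda)\,\one^{[\lambda]}}{1/k-\psi}.
\]

\begin{definition}\label{defGW}
Let $\lambda^i\in H^+_{\epsilon_i}$ for $i=1,\dots,n$. Summing over the graphs of genus $g$ with $n$ numbered \emph{legs}, which are unpaired half-edges labelled $(\epsilon_i,\lambda^i)$, put
\begin{equation}\label{eqA}
\cN_g(\lambda^1,\dots,\lambda^n)=\sum_\Gamma\frac1{|\Aut\Gamma|}\prod_{\rm edges}\frac{Q_e^{d}}{m_\epsilon d}\ \prod_{v}\big\langle I_\lambda,\dots,I_{\tilde\lambda},\tau_\sigma,\dots,\tau_\sigma\big\rangle_{g_v},
\end{equation}
with one $I$ for each half-edge or leg at $v$, and one $\tau_\sigma$ for each leaf. The closed potential $\cF_g$ is the case $n=0$. For branes on edges $e_1,\dots,e_n$, compact or not, the open potential is
\[
\cF_{g,n}=\sum_{\epsilon_i\in e_i}\ \sum_{\lambda^i\in H^+_{\epsilon_i}}\cN_g(\lambda^1,\dots,\lambda^n)\prod_{i=1}^n\frac{X_{\epsilon_i}^{\lambda^i}}{m_{\epsilon_i}d_{\epsilon_i}(\lambda^i)} .
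\]
\end{definition}

For an inner brane, the two sides of the edge give the positive and the negative windings. For special $\ff$ the denominator $w+w'$ of a bivalent vertex may vanish. Its weight is then defined as a limit in $\ff$, which exists by theorem \ref{thvertex}.

\section{B-model side}

\subsection{Invariants of the mirror curve and the main theorem}

Let $\omega_{g,n}$ and $F_g$ be the invariants of the mirror curve $(C,\dd x,\dd y,B)$, defined in appendix \ref{appTR}. We expand them on the necks and on the discs of the unpaired punctures, after two subtractions. We put $\hat\omega_{0,1}=\hat y_\nu\dd x+\phi-\text{const}\cdot\dd x$, with the constant chosen so that the period on $\gamma_\nu$ vanishes. We put $\hat\omega_{0,2}=B-\dd s_1\dd s_2/(s_1-s_2)^2$ when both points lie on the same neck or disc. In all other cases $\hat\omega_{g,n}=\omega_{g,n}$.

For 1-forms $\alpha,\beta$ with zero periods on the circles $\gamma_a$, put
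\[
\iota_\alpha\beta=\sum_a\frac1{2\pi\ii}\oint_{\gamma_a}\beta\int\!\alpha\ =-\iota_\beta\alpha .
\]

\begin{theorem}\label{thmain}
Let $\XX$ be a formal toric Calabi--Yau 3-orbifold and $\ff$ a framing. All the series $\cN_g(\lambda^1,\dots,\lambda^n)$, $n\ge0$, converge on the polydisc $\DD$ of proposition \ref{propsew}. Moreover:
\begin{enumerate}
\item For $g\ge0$, $n\ge1$ and any edges $e_1,\dots,e_n$, on the product of their necks or discs,
\[
\hat\omega_{g,n}=(-1)^{g-1+n}\,\dd_1\cdots\dd_n\,\cF_{g,n}.
\]
\item For $g\ge2$, $F_g=(-1)^{g-1}\cF_g$.
\item For $g\geq0$ and any compact edge $e=\{\epsilon,\epsilon'\}$, summing over the punctures $\nu$ of $\epsilon$,
\[
Q_e\frac{\partial\cF_g}{\partial Q_e}=\frac{(-1)^{g-1}}{4\pi\ii}\sum_\nu\oint_{\gamma_\nu}\frac{s_\nu}{\dd s_\nu}\Big[\hat\omega_{g-1,2}(p,p)+\sum_{g_1+g_2=g}\hat\omega_{g_1,1}(p)\hat\omega_{g_2,1}(p)\Big].
\]
At $Q=0$, with $\eta_b=\partial\eta_\tau/\partial\tau_b$, we have $\partial_{\tau_b}\cF_0=-\iota_{\eta_b}\phi$ and $\partial_{\tau_b}\cF_1=\iota_{\eta_b}\omega_{1,1}$.
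\end{enumerate}
\end{theorem}

Since $\cF_0$ and $\cF_1$ vanish at the origin, part 3 determines them.

\subsection{Invariants of a sewn curve as graphs}

In this subsection the sewing datum is arbitrary. Let $\omega^0_{g,n}$ be the invariants of $(C^0,\dd x,\dd y_0,B^0)$, with $\omega^0_{g,0}$ its free energy. For $d\ge1$ put
\[
r_{\nu,d}\,\alpha=\frac1{2\pi\ii}\oint_{\gamma_\nu}s_\nu^{-d}\alpha,\qquad \eta_{\nu,d}(p)=r_{\nu,d}B^0(p,\cdot).
\]
If $\omega$ has poles only at branchpoints, no residues and no periods on $\cA^0$, then it is determined by its principal parts, so that
\begin{equation}\label{eqrepro}
\iota_{B^0(\cdot,p)}\,\omega=\omega(p),\qquad \iota_{\eta_{\nu,d}}\,\omega=r_{\nu,d}\,\omega .
\end{equation}

Consider connected graphs whose vertices are labelled by a genus, with $n$ numbered legs and any number of leaves. The two halves of an edge are labelled $(\nu,d)$ and $(\nu',d)$, and the edge has weight $-q_\nu^d/d$. We attach the form $B^0(\cdot,p_i)$ to the $i$-th leg, where $p_i\in U$, the form $\eta_\tau$ to a leaf, and the form $\eta_{\nu,d}$ to a half-edge $(\nu,d)$. The weight of a vertex of genus $g_v$ and valence $n_v$, with attached forms $\eta_1,\dots,\eta_{n_v}$, is:
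\begin{itemize}
\item $\iota_{\eta_1}\cdots\iota_{\eta_{n_v}}\omega^0_{g_v,n_v}$ if the vertex is stable, that is $2g_v-2+n_v>0$;
\item for type $(0,2)$: $\eta_2(p)$ if $\eta_1$ is a leg $p$, and $r_{\nu,d}\,\eta_2$ if $\eta_1$ is a half-edge $(\nu,d)$;
\item for type $(0,1)$: $r_{\nu,d}(\hat y_\nu\dd x)$ if $\eta_1$ is a half-edge $(\nu,d)$;
\item zero in all other cases.
\end{itemize}
Let $W_{g,n}$ be the sum of the weights of the graphs of genus $g$ with $n$ legs, each divided by $|\Aut\Gamma|$. It is a formal series in $(q,\tau)$, and $W_{0,1}$ has no constant term.

\begin{theorem}[Sewing]\label{thsew}
The Taylor series at $(q,\tau)=0$ of $\phi$, of $\omega_{g,n}|_{U^n}$ for $n\ge1$ and $(g,n)\ne(0,1)$, and of $F_g$ for $g\ge2$, are respectively $W_{0,1}$, $W_{g,n}$ and $W_{g,0}$.
\end{theorem}

The proof uses two operators. The first acts on 1-forms on the circles $\gamma_\nu$, and the second on bar-invariant quadratic differentials on the circles $\gamma_a$:
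\[
L\alpha=-\sum_{\nu\ {\rm paired}}\ \sum_{d\ge1}\frac{q_\nu^d}{d}\,(r_{\nu',d}\,\alpha)\,\eta_{\nu,d},\qquad
K\cR(p_0)=\sum_a\frac1{2\pi\ii}\oint_{p\in\gamma_a}\frac{\frac12\int_{\bar p}^pB^0(p_0,\cdot)}{(y_0-\bar y_0)\dd x}\,\cR(p).
\]
For $g,n\ge0$ and $J=(p_1,\dots,p_n)$ in the interior of $U$, consider the equation
\begin{equation}\label{eqE}
W_{g,n+1}(\cdot,J)=S_{g,n}+L\,W_{g,n+1}(\cdot,J)+K\cR_{g,n},
\end{equation}
where
\[
\cR_{g,n}(p)=W_{g-1,n+2}(p,\bar p,J)+\sum_{\substack{g_1+g_2=g\\ I\sqcup I'=J}}W_{g_1,|I|+1}(p,I)\,W_{g_2,|I'|+1}(\bar p,I').
\]
The sum includes the terms with $W_{0,1}$. The sources are $S_{0,0}=\eta_\tau+L(\hat y\,\dd x)$ and $S_{0,1}=B^0(\cdot,p_1)$, and all others are zero.

\begin{lemma}\label{lemB}
The system \eqref{eqE} holds with $\phi$ in place of $W_{0,1}$ and $\omega_{g,n}$ in place of the other $W_{g,n}$.
\end{lemma}

This is proved in appendix \ref{appsew}, from Cauchy's formula and the loop equations.

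\begin{lemma}\label{lemA}
The graph sums $W_{g,n}$ satisfy \eqref{eqE}.
\end{lemma}

\begin{proof}
We sort the graphs according to the vertex $v$ which carries the first leg.

Suppose $v$ has type $(0,2)$. If its other end is a leg or a leaf, we get $B^0(\cdot,p_1)$ or $\eta_\tau$. Otherwise its other end is a half-edge $(\nu,d)$. Remove $v$ and this edge, and make the half-edge $(\nu',d)$ into a leg. By \eqref{eqrepro}, these graphs sum to $LW_{g,n+1}$, except when only a vertex of type $(0,1)$ remains. That case gives $L(\hat y\,\dd x)$.

Suppose $v$ is stable. Apply the recursion \eqref{eqTR} for $\omega^0$ at $v$, taking the other variables on circles larger than the contour of $p$. Then apply the operators $\iota_\eta$ to these variables. Since $\iota_\eta B^0(p,\cdot)=\eta(p)$ for $p$ inside the contour, we obtain $K$ applied to a sum of graphs with two new legs $p,\bar p$. In each of them, either the genus of $v$ has dropped by one, or $v$ has split into two vertices, neither of type $(0,1)$. The result is connected of genus $g-1$, or has two components with one new leg each.

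Conversely, every graph of non-zero weight in $\cR_{g,n}$ arises exactly once in this way. One deletes the two new legs and merges their vertices, or raises the genus if it is the same vertex. To check the symmetry factors, number the leaves, and number and orient the edges. A graph is then a partition of a fixed set of ends into blocks with genera, and the operation above splits one block. Thus these graphs sum to $K\cR_{g,n}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thsew}]
By proposition \ref{propsew} and the recursion, $\phi$, $\omega_{g,n}$ and $F_g$ are holomorphic on $\DD$. Neither $L$ nor $W_{0,1}$ has a constant term. So \eqref{eqE} expresses the terms of a given order of $W_{g,n+1}$ through its terms of lower order and through the $W_{g',n'}$ with $2g'+n'<2g+n+1$. The equality in the interior of $U$ extends to the boundary by continuity. By induction, lemmas \ref{lemB} and \ref{lemA} give the statement for $n\ge1$.

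For $g\ge2$, the definition of $F_g$ now reads
\[
(2-2g)F_g=\iota_{y_0\dd x}W_{g,1}+\iota_{W_{0,1}}W_{g,1}.
\]
We write both terms as sums over the graphs $\Gamma$ of $W_{g,0}$. Let $\ell(\Gamma)$ be the number of leaves plus the number of vertices of type $(0,1)$.

By the dilaton equation \eqref{eqdil}, the first term counts $\Gamma$ with multiplicity $\sum(2-2g_v-n_v)$, where the sum runs over the vertices not of type $(0,1)$. This multiplicity equals $2-2g-\ell(\Gamma)$.

For the second term, write $W=W^s+W^u$, according to whether the leg is on a stable or an unstable vertex. The forms $W^u$ are holomorphic at the branchpoints, so they pair to zero with each other. The forms $W^s$ pair to zero with each other by Riemann's bilinear relations, since they have no periods on $\cA^0$. Hence the second term is
\[
\iota_{W^u_{0,1}}W^s_{g,1}-\iota_{W^u_{g,1}}W^s_{0,1},\qquad
W^u_{0,1}=\eta_\tau+L(W_{0,1}+\hat y\,\dd x),\quad W^u_{g,1}=LW_{g,1}.
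\]
Call an \emph{arrow} of $\Gamma$ either a leaf, oriented outwards, or an edge which cuts off a subgraph of genus zero, oriented towards that subgraph. The expression above counts $\Gamma$ with multiplicity
\[
\#\{\text{arrows starting at a stable vertex}\}-\#\{\text{arrows ending at a stable vertex}\}.
\]
At a vertex of type $(0,2)$ as many arrows start as end. At a vertex of type $(0,1)$ one arrow ends and none starts. A leaf ends at no vertex. So the multiplicity is $\ell(\Gamma)$, and the two terms add up to $(2-2g)W_{g,0}$.
\end{proof}

\subsection{Weight of vertices}

We return to the sewing datum of definition \ref{defmirror}. For $d_\epsilon(\lambda)>0$ put
\[
r_\lambda\alpha=\sum_{\nu\ {\rm of}\ \epsilon}\frac1{2\pi\ii}\oint_{\gamma_\nu}X^{-\lambda}\alpha .
\]
Write $\lambda=d\lambda^0+jv$. Then $r_\lambda=\sum_\nu X^{-jv}(\nu)\,r_{\nu,d}$, and $X^v(\nu)$ runs over the $m_\epsilon$-th roots of $-1$. By orthogonality of characters,
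\begin{equation}\label{eqfourier}
\sum_{\nu\ {\rm of}\ \epsilon}r_{\nu,d}\otimes r_{\nu',d}=\frac1{m_\epsilon}\sum_{\lambda\in H_\epsilon,\ d_\epsilon(\lambda)=d}r_\lambda\otimes r_{-\lambda}.
\end{equation}
We may therefore label the half-edges by $\lambda$, replacing $r_{\nu,d}$ with $r_\lambda$. An edge then has weight $-Q_e^d/(m_\epsilon d)$. As $B^0$ vanishes between different components, each vertex belongs to a single triangle.

\begin{theorem}\label{thvertex}
A vertex of genus $g$ in the triangle $\sigma$, with half-edges $\lambda^1,\dots,\lambda^n$ and $l$ leaves, has weight
\[
(-1)^{g-1+n}\,\big\langle I_{\lambda^1},\dots,I_{\lambda^n},\tau_\sigma,\dots,\tau_\sigma\big\rangle_{g,n+l}.
\]
This holds in the unstable cases too.
\end{theorem}

The proof is in appendix \ref{appvertex}.

\subsection{Finishing the proof}

\begin{proof}[Proof of theorem \ref{thmain}]
Apply $r_{\lambda^1}\otimes\dots\otimes r_{\lambda^n}$ to $\hat\omega_{g,n}$. By theorem \ref{thsew} this gives a sum over the graphs of \eqref{eqA}. For $(0,1)$, the term $\hat y_\nu\dd x$ supplies the graph with one vertex and one leg. For $(0,2)$, the subtracted kernel contributes nothing: on nested contours, each term of its expansion has a pole in one of the variables, and is killed by the corresponding $r_\lambda$.

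Consider a graph with $E$ edges, and let $n_v$ now count the half-edges and legs at $v$. By theorem \ref{thvertex}, its weight is the weight in \eqref{eqA} multiplied by
\[
(-1)^E\prod_v(-1)^{g_v-1+n_v}=(-1)^{g-1+n},
\]
since $E+\sum(g_v-1)=g-1$ and $\sum n_v=2E+n$. Therefore
\[
(r_{\lambda^1}\otimes\dots\otimes r_{\lambda^n})\,\hat\omega_{g,n}=(-1)^{g-1+n}\cN_g(\lambda^1,\dots,\lambda^n),\qquad W_{g,0}=(-1)^{g-1}\cF_g .
\]
With theorem \ref{thsew}, this gives part 2, and convergence on $\DD$ for all series except $\cF_0$ and $\cF_1$.

A holomorphic form $\alpha$ with zero periods on the necks or discs of $e$ has the Laurent expansion
\[
\alpha=\sum_{\epsilon\in e}\ \sum_{\lambda\in H_\epsilon^+}\frac{r_\lambda\alpha}{m_\epsilon d_\epsilon(\lambda)}\,\dd X_\epsilon^\lambda .
\]
Applying this in each variable of $\hat\omega_{g,n}$ gives part 1.

The operator $Q_e\partial/\partial Q_e$ marks an edge and multiplies its weight by $d$. Cutting that edge gives
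\[
Q_e\frac{\partial W_{g,0}}{\partial Q_e}=-\sum_{\nu\ {\rm of}\ \epsilon}\ \sum_{d\ge1}Q_e^d\,(r_{\nu,d}\otimes r_{\nu',d})\Big[\hat\omega_{g-1,2}+\sum_{g_1+g_2=g}\hat\omega_{g_1,1}\otimes\hat\omega_{g_2,1}\Big].
\]
On a neck, the coefficients of $s_\nu^{d-1}\dd s_\nu$ and $s_\nu^{-d-1}\dd s_\nu$ in $\alpha$ are $r_{\nu,d}\alpha$ and $-Q_e^dr_{\nu',d}\alpha$. This turns the last formula into the contour integral of part 3. At $Q=0$ every graph has a single vertex, and $\partial/\partial\tau_b$ replaces one leaf by $\eta_b$. This gives the two remaining formulas. The right-hand sides in part 3 are holomorphic on $\DD$, so $\cF_0$ and $\cF_1$ converge there too.
\end{proof}

As an example with no punctures at all, cut the torus $\mathbb R^2/N$ into the triangle with vertices $(0,0),(1,0),(0,1)$ and its complement. The resulting $\XX$ is the formal neighbourhood of the banana configuration \cite{KL,Bryan}. Its three edges have normals $d_1=(1,0)$, $d_2=(0,1)$ and $d_3=(-1,-1)$.

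\begin{corollary}\label{corbanana}
Let $f\ne0,-1$, and let $Q_1,Q_2,Q_3$ be small and non-zero. Let $C$ be the marked genus two curve whose period matrix $\Omega$ satisfies
\[
e^{2\pi\ii\Omega_{11}}=Q_1Q_3,\qquad e^{2\pi\ii\Omega_{22}}=Q_2Q_3,\qquad e^{2\pi\ii\Omega_{12}}=Q_3 .
\]
Let $\dd u_1,\dd u_2$ be its normalized holomorphic differentials, and let $B$ be normalized on the $A$-cycles. Put $\dd x=-2\pi\ii(\dd u_1+f\,\dd u_2)$ and $\dd y=-2\pi\ii\,\dd u_2$. Then for every $g\ge2$, the free energy $F_g(C,\dd x,\dd y,B)$ is $(-1)^{g-1}$ times the genus $g$ potential of the banana configuration.
\end{corollary}

\begin{proof}
Take $\ff=(1,f)$ and $\ff'=(0,1)$. The mirror curve has genus two. Take the circles of the edges $1$ and $2$ as $A$-cycles. By proposition \ref{propcurve}.2, the two components of $\dd\log Z$ are $2\pi\ii\,\dd u_1$ and $2\pi\ii\,\dd u_2$. The cycle $B_j$ passes through neck $j$ and returns through neck $3$. By proposition \ref{propcurve}.1, the monodromy of $Z$ along it is $Q_j^{d_j}Q_3^{-d_3}$, the orientation being fixed by $\mathrm{Im}\,\Omega>0$. This gives the period matrix, which determines the curve by Torelli's theorem. Now apply theorem \ref{thmain}.
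\end{proof}

Here $Z$ is the Abel--Jacobi map, so the mirror curve is a theta divisor, as proposed in \cite{HIV,KL}. The variables above are those in which Bryan and Pietromonaco \cite[appendix]{Bryan} express the potentials of the banana manifold as Siegel modular forms, assuming the Gromov--Witten/Donaldson--Thomas correspondence.

\section{Conclusion}

The BKMP correspondence needs no global hypothesis on the toric diagram. It follows from the case of one vertex and from theorem \ref{thsew}, which holds for any spectral curve with logarithmic punctures. The linear relations between the K\"ahler parameters of a toric orbifold serve only to make $Z$ single-valued on the mirror curve, and the recursion does not use this.

We have kept the usual assumption that the framing is not parallel to a side. It cannot be dropped for the ordinary recursion: for $\CC^3$ with such a framing there is no branchpoint, so that $F_g=0$, whereas the constant map invariants are non-zero (compare \cite{BS}). As in \cite{FLYZb}, the framings of all the branes are induced by the single vector $\ff$. We have not treated the descendant version of \cite{FLYZa}.

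\appendix

\section{Invariants of spectral curves}\label{appTR}

Let $C$ be a compact Riemann surface, with differentials $\dd x,\dd y$ as in section \ref{secsew}, and let $B$ be normalized on a Lagrangian subspace $\cA$. With local primitives $x,y$, put $\omega_{0,1}=y\,\dd x$ and $\omega_{0,2}=B$. For $2g-1+n>0$ and $g\geq2$ respectively, define \cite{EO07}
\begin{multline}\label{eqTR}
\omega_{g,n+1}(p_0,J)=\sum_a\Res_{p=a}\frac{\frac12\int_{\bar p}^pB(p_0,\cdot)}{(y(p)-y(\bar p))\dd x(p)}\Big[\omega_{g-1,n+2}(p,\bar p,J)\\
+{\sum}'\omega_{g_1,|I|+1}(p,I)\,\omega_{g_2,|I'|+1}(\bar p,I')\Big],
\end{multline}
\[
F_g=\omega_{g,0}=\frac1{2-2g}\sum_a\Res_a\ \omega_{g,1}\int y\,\dd x .
\]
The sum runs over $g_1+g_2=g$ and $I\sqcup I'=J$, and the prime excludes the terms with $\omega_{0,1}$. These invariants do not depend on the choice of primitives. We use the following properties \cite{EO07,BEO}.
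\begin{itemize}
\item The stable $\omega_{g,n}$ are symmetric. They have poles only at the branchpoints, no residues, and no periods on $\cA$.
\item \emph{Loop equations.} Near each branchpoint, $\omega_{g,n+1}(p,J)+\omega_{g,n+1}(\bar p,J)$ is $\dd x$ times a holomorphic function of $x$. The bracket in \eqref{eqTR}, with the excluded terms restored, is $\dd x^2$ times a holomorphic function of $x$.
\item \emph{Dilaton equation.} If $(g,n)$ is stable or equal to $(0,2)$, then
\begin{equation}\label{eqdil}
\sum_a\Res_{p=a}\ \omega_{g,n+1}(p,J)\int^py\,\dd x=(2-2g-n)\,\omega_{g,n}(J).
\end{equation}
\end{itemize}

Put $\nabla\alpha=-\dd(\alpha/\dd x)$. Let $\theta_a=B(\cdot,a)/\dd\zeta$ be the normalized form with principal part $\dd\zeta/\zeta^2$ at $a$. Then
\begin{equation}\label{eqBB}
(\nabla_1+\nabla_2)B=\sum_a\theta_a\otimes\theta_a .
\end{equation}
Indeed, the pole on the diagonal cancels on the left. In the first variable, both sides then have the same principal parts and no periods on $\cA$.

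Let $\cL_a[\alpha](u)=(2\pi u)^{-1/2}\int e^{-u\zeta^2/2}\alpha$ be the formal Laplace transform at $a$. It sends $\zeta^{2j}\dd\zeta$ to $(2j-1)!!\,u^{-j-1}$ and kills the odd terms. It satisfies $\cL_a[\nabla\alpha]=-u\cL_a[\alpha]$. Equation \eqref{eqBB} is the factorization property of $B$ required in the next theorem.

\begin{theorem}[Eynard \cite{Ey14}; Dunin-Barkowski, Orantin, Shadrin, Spitz \cite{DOSS}]\label{thDOSS}
Consider the Frobenius algebra with orthonormal basis $e_a$ and idempotents $-y'_ae_a$, where $y_a'=(\dd y/\dd\zeta)(a)$, and let $\one$ be its unit. Define
\[
R^{-1}(1/u)\,e_a=-\sum_b\cL_b[\theta_a]\,e_b,\qquad\text{and suppose that}\qquad R^{-1}(1/u)\,\one=-u\sum_b\cL_b[\dd y]\,e_b .
\]
Let $\Omega$ be the cohomological field theory obtained by the action of $R$, and put $\Theta=\sum_ae_a\theta_a$. Then for $n\ge1$ and $2g-2+n>0$,
\[
\omega_{g,n}=\sum_{j_1,\dots,j_n\ge0}\int_{\Mbar_{g,n}}\Omega_{g,n}\big(\nabla^{j_1}\Theta(p_1),\dots,\nabla^{j_n}\Theta(p_n)\big)\,\psi_1^{j_1}\cdots\psi_n^{j_n}.
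\]
\end{theorem}

\section{Proofs of proposition \ref{propsew} and lemma \ref{lemB}}\label{appsew}

We take $\rho$ so small that the coordinate discs of radius $2\rho$ are disjoint, and that $y_0-\bar y_0$ vanishes only at the centres of the branchpoint discs.

\subsection{Cauchy's formula}

Let $c$ be a puncture or a branchpoint, with coordinate $z$. The form $\eta_{c,d}=\Res_{z=0}z^{-d}B^0(\cdot,z)$ has the single principal part $d\,z^{-d-1}\dd z$. By Cauchy's estimates, $\|\eta_{c,d}\|=O(d\rho^{-d})$. For a form $\alpha=\sum_j\alpha_jz^{j-1}\dd z$ on $\gamma_c$ with absolutely convergent series, put
\[
P_c\alpha=\sum_{d\ge1}\frac{\alpha_{-d}}d\,\eta_{c,d}=\frac1{2\pi\ii}\oint_{p\in\gamma_c}\alpha(p)\int_c^pB^0\ \in\cE .
\]
The operators $P_c$ are bounded, and $P_cP_{c'}=\delta_{c,c'}P_c$. We have $P_c\alpha=0$ exactly when $\alpha$ extends to the disc with at most a simple pole at $c$. If $\alpha\in\cE$ has zero periods on the circles and on $\cA^0$, then
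\begin{equation}\label{eqCauchy}
\alpha=\sum_cP_c\alpha,
\end{equation}
because the difference extends to a holomorphic form on $C^0$ with no periods on $\cA^0$.

We have $K\cR=\sum_aP_a\big(\cR/((y_0-\bar y_0)\dd x)\big)$, since the argument of $P_a$ is anti-invariant. Absolutely convergent Fourier series form a Banach algebra, so $\phi\mapsto K(\phi\bar\phi)$ is a bounded quadratic map on $\cE$. For $|q|<\rho^2/2$, the operator $L$ is holomorphic in $q$ and has norm $O(|q|)$.

\subsection{Necks and branchpoints}

\begin{lemma}\label{lemneck}
A form $\alpha$ on $\gamma_\nu\cup\gamma_{\nu'}$ is the boundary value of a holomorphic form on the neck, up to a constant multiple of $\dd x$ on each circle, if and only if $P_\nu\alpha=P_\nu L\alpha$ and $P_{\nu'}\alpha=P_{\nu'}L\alpha$.
\end{lemma}

\begin{proof}
On the neck, $s_{\nu'}^{d-1}\dd s_{\nu'}=-q_\nu^ds_\nu^{-d-1}\dd s_\nu$. So the Laurent coefficients $\alpha_j,\alpha_j'$ on the two circles must satisfy $\alpha_{-d}=-q_\nu^d\alpha'_d$ and $\alpha'_{-d}=-q_\nu^d\alpha_d$ for $d\ge1$. These are the stated equations. If they hold, $\sum_{d\ge1}(\alpha_ds_\nu^{d-1}\dd s_\nu+\alpha_d's_{\nu'}^{d-1}\dd s_{\nu'})$ is the extension.
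\end{proof}

Call a function on $\gamma_a$ \emph{regular} if it is the boundary value of a holomorphic function of $x$ on the disc $|x-x(a)|<\rho^2/2$.

\begin{lemma}\label{lembranch}
Let $\alpha$ be a form with zero period on $\gamma_a$, and let $\cR$ be an invariant quadratic differential. Then $P_a\alpha=P_aK\cR$ if and only if the functions
\[
A_1=\frac{\alpha+\bar\alpha}{\dd x},\qquad A_2=\frac{y_0\bar\alpha+\bar y_0\alpha}{\dd x}+\frac{\cR}{\dd x^2}
\]
are both regular.
\end{lemma}

\begin{proof}
The equation says that $\alpha-\cR/((y_0-\bar y_0)\dd x)$ extends holomorphically to $|\zeta|<\rho$. Its invariant part extends if and only if $A_1$ is regular. Its anti-invariant part extends if and only if its product with $(y_0-\bar y_0)/\dd x$ is regular, because this factor is an anti-invariant holomorphic vector field without zeros. That product equals $\frac12(y_0+\bar y_0)A_1-A_2$.
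\end{proof}

\subsection{Proof of proposition \ref{propsew}}

The first equation of the system \eqref{eqE} is
\begin{equation}\label{eqphi}
\phi=\eta_\tau+L(\phi+\hat y\,\dd x)+K(\phi\bar\phi).
\end{equation}
At $(\phi,q,\tau)=0$ the right-hand side vanishes, together with its derivative in $\phi$. By the implicit function theorem in $\cE$, there is a unique small solution, holomorphic on a polydisc $\DD$. It remains to show that a small $\phi$ comes from a sewn curve exactly when it solves \eqref{eqphi}.

By \eqref{eqCauchy}, equation \eqref{eqphi} is equivalent to (S3) together with its images under all the $P_c$. We examine these in turn.

-- At an unpaired puncture the equation is $P_\nu\phi=0$. It says that $\phi/\dd x$ extends holomorphically, which is (S2) on that disc.

-- On a neck, by lemma \ref{lemneck}, it says that the functions $\hat y_\nu+\phi/\dd x$ and $\hat y_{\nu'}+\phi/\dd x$ extend and differ by a constant. As the residues of $\dd x,\dd y_0$ at $\nu,\nu'$ are opposite, this is (S2) on the neck.

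-- At a branchpoint, by lemma \ref{lembranch} with $\cR=\phi\bar\phi$, it says that $y+\bar y$ and $y\bar y$ are regular. This is necessary for (S1) and (S2). Conversely, if it holds, then $(y-\bar y)^2$ is regular and close to $(y_0-\bar y_0)^2$. By Rouch\'e's theorem it has exactly one zero in the $x$-disc, and this zero is simple. So the curve
\[
\{(x,Y):\ Y^2-(y+\bar y)Y+y\bar y=0\}
\]
is a disc which fills $\gamma_a$ as required. The filling is unique, since its branch value must be that zero.

These discs, the surface $U$ and the necks $s_\nu s_{\nu'}=q_\nu$ glue to a proper flat family of nodal curves over $\DD$. The statement on $B$ is standard \cite{Fay,Yam}, for the following reason. The differentials with a double pole at a given smooth point are sections of a twist of the relative dualizing sheaf, and they form a vector bundle on $\DD$. On the central fibre, a section of the dualizing sheaf with no periods on $\cA$ has no residues at the nodes, and hence is zero. So, after shrinking $\DD$, the normalization conditions have a unique solution, holomorphic on $\DD$. It is symmetric because $\cA$ is Lagrangian. \qed

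\subsection{Proof of lemma \ref{lemB}}

The case $(g,n)=(0,0)$ is \eqref{eqphi}. Otherwise let $\alpha=\omega_{g,n+1}(\cdot,J)$. By continuity we may assume that all $q_\nu\neq0$. The form $\alpha-S_{g,n}$ lies in $\cE$ and has zero periods on the circles and on $\cA^0$. Also $P_cS_{g,n}=0$. So \eqref{eqCauchy} gives $\alpha=S_{g,n}+\sum_cP_c\alpha$.

The form $\alpha$ is holomorphic on the necks and at the unpaired punctures. By lemma \ref{lemneck}, $\sum_\nu P_\nu\alpha=L\alpha$.

The loop equations hold on the whole disc filling $\gamma_a$, since the branchpoint is the only possible pole there. For $\omega_{0,2}$ they simply say that an invariant holomorphic form is $\dd x$ times a holomorphic function of $x$. Substituting $\omega_{0,1}=y_0\dd x+\phi$, they state that the functions $A_1,A_2$ of lemma \ref{lembranch} are regular for $\cR=\cR_{g,n}$. Hence $\sum_aP_a\alpha=K\cR_{g,n}$. \qed

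\section{Invariants of the vertex: proof of theorem \ref{thvertex}}\label{appvertex}

We work on one curve $C_\sigma$.

\subsection{The Frobenius algebra}

For a branchpoint $a$ put $\chi_a(h)=Z^{b_h}(a)\,(w_3/z_3(a))^{|h|}$. The maps $\one_h\mapsto\chi_a(h)$ are the $|G|$ characters of the algebra $V$. Let $\pi_a$ be the corresponding idempotents. Since $\sum_a\chi_a(h)=|G|\delta_{h,0}$, equation \eqref{eqyprime} gives
\[
(\pi_a,\pi_a)=\frac1{|G|^2w_1w_2w_3}=-(y_a')^2 .
\]
Thus $V$ with the pairing $-(\,,)$ is the algebra of theorem \ref{thDOSS}, with $e_a=-\pi_a/y_a'$. Reversing the sign of the pairing multiplies a cohomological field theory by $(-1)^{g-1}$, and commutes with the action of $R$. We have
\[
\one_h=-\sum_a\chi_a(h)y_a'e_a,\qquad \Theta=-\sum_h\one^h\xi_h,\qquad\text{where}\quad \xi_h=-\sum_a\chi_a(h)y_a'\theta_a .
\]

\subsection{The forms $\xi_h$}

Put $\beta_h=Z^{b_h}z_3^{1-|h|}\varpi/|G|$, which is a constant multiple of $t^{c_1-1}(1-t)^{c_2-1}\dd t$. Put
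\[
\kappa_h(u)=u^{2-|h|}\frac{\Gamma(uw_3+c_3)}{\Gamma(uw_3+c_3+1-|h|)},
\]
which equals $u/w_3$, $u$ or $uw_3+c_3-1$ for $|h|=0,1,2$. We claim that
\begin{equation}\label{eqxi}
\xi_h=\kappa_h(-\nabla)\beta_h .
\end{equation}

By \eqref{eqyprime}, both sides have the principal part $-\chi_a(h)y_a'\,\dd\zeta/\zeta^2$ at $a$. For $|h|\le1$, the form $\beta_h$ has at most simple poles. So the right-hand side is exact and holomorphic at the punctures, and \eqref{eqxi} follows.

For $|h|=2$ all the $c_i$ are positive, and $\beta_h$ has poles only over $t=\infty$. There it is a constant multiple of $e^{(1-c_3)x/w_3}\dd x$, plus terms $O(e^{-c_3x/w_3})\dd x$, which are holomorphic. The operator $\kappa_h(-\nabla)$ kills the first term. So the difference of the two sides of \eqref{eqxi} is holomorphic. As $B_\sigma$ is Galois invariant, this difference has the same character as $\beta_h$. Hence it is $\beta_h$ times a polynomial in $t$. Since $c_1+c_2>1$, holomorphy over $t=\infty$ forces this polynomial to be zero.

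In particular, comparing principal parts in the first case,
\begin{equation}\label{eqxi01}
\xi_0=-\nabla\dd y_0,\qquad \xi_h=\nabla\eta_h\quad(|h|=1).
\end{equation}

\subsection{Laplace transforms}

Suppose first that $w_1,w_2>0$. The path of steepest descent through $a$ is a lift of $0<t<1$. By \eqref{eqxi}, $\cL_a[\xi_h]$ is, up to its leading factor, the asymptotic series of
\[
\kappa_h(u)\int_0^1t^{uw_1+c_1-1}(1-t)^{uw_2+c_2-1}\dd t=\kappa_h(u)\frac{\Gamma(uw_1+c_1)\Gamma(uw_2+c_2)}{\Gamma(-uw_3+|h|-c_3)} .
\]
The leading term is fixed by the principal part of $\xi_h$. Using $\hat\Gamma_c(-s)\hat\Gamma_{1-c}(s)=1$ and $\hat\Gamma_{c+1}(s)=(1+c/s)\hat\Gamma_c(s)$, we get
\[
\cL_a[\xi_h]=\chi_a(h)\,y_a'\prod_i\hat\Gamma_{c_i}(uw_i).
\]
After division by $\chi_a(h)y'_a$, the coefficients of both sides are rational in $w$. So the identity holds for every framing.

It says that the matrices $R$ of theorems \ref{thQRR} and \ref{thDOSS} coincide. The hypothesis on $\one$ in theorem \ref{thDOSS} holds, because $\cL_a[\xi_0]=u\cL_a[\dd y_0]$. Therefore, in the stable range,
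\begin{equation}\label{eqvertex}
\omega^0_{g,n}=(-1)^{g-1}\Big\langle\sum_j\psi^j\nabla^j\Theta(p_1),\dots,\sum_j\psi^j\nabla^j\Theta(p_n)\Big\rangle_{g,n}.
\end{equation}

\subsection{Residues at the punctures}

By \eqref{eqX}, $r_\lambda\nabla=k\,r_\lambda$. By Galois invariance, $r_\lambda\xi_h=0$ unless $h=[\lambda]$. In that case
\[
X^{-\lambda}\beta_h=\frac{(-1)^{n_1+n_2+1}}{|G|}\,t^{-n_1-1}(1-t)^{\mu_2-1}\dd t .
\]
Summing the residues over the cover of degree $|G|$, and using $\mu_2-n_1=|h|-\mu_3$, we find
\[
r_\lambda\xi_h=(-k)^{2-|h|}\frac{\Gamma(\mu_3)}{\Gamma(\mu_3+1-|h|)}\cdot(-1)^{n_2+1}\frac{\Gamma(\mu_2)}{n_1!\,\Gamma(|h|-\mu_3)}=k\,D(\lambda).
\]
The last step is the reflection formula for generic $\ff$, and continuity in general. Hence
\begin{equation}\label{eqres}
r_\lambda\Theta=-kD(\lambda)\one^{[\lambda]},\qquad r_\lambda\sum_j\psi^j\nabla^j\Theta=-I_\lambda .
\end{equation}

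\subsection{The weights}

\emph{Stable vertices.} By \eqref{eqrepro} and \eqref{eqres}, a half-edge inserts $-I_\lambda$ in \eqref{eqvertex}. For a leaf, \eqref{eqyprime} gives $\iota_{\eta_h}\Theta=-\sum_a\chi_a(h)y_a'e_a=\one_h$. For $j\ge1$, integration by parts gives
\[
\iota_{\eta_h}\nabla^j\Theta=\sum_a\Res_a\frac{\eta_h}{\dd x}\nabla^{j-1}\Theta=0,
\]
since the integrand has no other poles. So a leaf inserts $\tau_\sigma$. This proves the theorem for stable vertices with $n+l\geq1$.

In the same way $\iota_{y_0\dd x}\nabla^j\Theta=-\delta_{j,1}\one_0$. The dilaton equation on $\Mbar_{g,1}$ then gives $\omega^0_{g,0}=(-1)^{g-1}\langle\,\rangle_{g,0}$ for $g\ge2$.

\smallskip\noindent\emph{Type $(0,1)$.} By \eqref{eqxi01}, $\xi_0=\nabla^2(\hat y_\nu\dd x)$. So $r_\lambda(\hat y\,\dd x)=\delta_{[\lambda],0}D(\lambda)/k=\langle I_\lambda\rangle_{0,1}$.

\smallskip\noindent\emph{Type $(0,2)$ with a leaf.} By \eqref{eqxi01}, $r_\lambda\eta_h=\delta_{[\lambda],h}D(\lambda)=\langle I_\lambda,\one_h\rangle_{0,2}$.

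\smallskip\noindent\emph{Type $(0,2)$ with half-edges $\lambda,\tilde\lambda$.} The right-hand side of \eqref{eqBB} is $-(\Theta,\Theta)$. By \eqref{eqres},
\[
(k+\tilde k)\,(r_\lambda\otimes r_{\tilde\lambda})B_\sigma=-k\tilde k\,D(\lambda)D(\tilde\lambda)\,(\one^{[\lambda]},\one^{[\tilde\lambda]}).
\]
So the weight is $-\langle I_\lambda,I_{\tilde\lambda}\rangle_{0,2}$ when $k+\tilde k\ne0$, which is true for generic $\ff$. The weight is continuous in $\ff$, which covers the remaining framings. \qed

\end{document}
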